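\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\L{\mathbb{L}}
\def\T{\mathbb{T}}
\def\1{\mathbf{1}}
\def\cC{\mathcal{C}}
\def\cH{\mathcal{H}}
\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}
\def\coh{\mathrm{coh}}
\def\mot{\mathrm{mot}}
\def\UB{U\hspace{-1pt}B_1}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\BBox}{Box}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Spec}{Spec}
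\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[The monodromy conjecture for the cohomology of contact loci]{The monodromy conjecture for the cohomology of contact loci of nondegenerate singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We refine the Hodge realization of the local motivic zeta function to a series that records each cohomology group of each contact locus. This series can have poles that the motivic zeta function does not have. We prove that, for every Newton nondegenerate singularity, all of its poles give nearby eigenvalues of monodromy. There is no restriction on the dimension or on the Newton polyhedron.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

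A hypersurface singularity can be probed with arcs. The arcs along which its equation vanishes to order $m$, with leading coefficient one, form the $m$th contact locus, and the classes of these loci are the coefficients of the local motivic zeta function. The monodromy conjecture says that the poles of this series are logarithms of eigenvalues of monodromy. Larson, Payne, and Stapledon proved it for nondegenerate singularities with simplicial Newton polyhedra \cite{LPS}.

Passing to a class in a Grothendieck ring is a way of taking an Euler characteristic, and unwanted poles are usually removed by cancelling terms of opposite sign. One may therefore ask whether the conjecture is only a property of alternating sums, or whether it already holds for the individual cohomology groups of the contact loci. In this paper we show that it holds for the individual groups, for all nondegenerate singularities.

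\subsection{Main results}

Let $f \in \C[x_1,\ldots,x_n]$ be a nonzero polynomial with $f(0)=0$. For a face $G$ of its Newton polyhedron $\Newt(f)$, write $f_G$ for the sum of the terms of $f$ with exponents in $G$. We call $f$ \emph{nondegenerate} if $f_G=0$ defines a smooth subscheme of $(\C^*)^n$ for every compact face $G$. A \emph{nearby eigenvalue of monodromy} is a number that is an eigenvalue of monodromy, on the cohomology of the Milnor fiber, at some point of $f^{-1}(0)$ in every neighborhood of the origin.

For $m \geq 1$, let $J_m = (t\C[t]/t^{m+1})^n$. The $m$th \emph{contact locus} is
\[
\cX_m := \{ \gamma \in J_m : f(\gamma) \equiv t^m \bmod t^{m+1} \},
\]
with the automorphism $\gamma(t) \mapsto \gamma(e^{2\pi i/m}t)$. In the normalization of \cite{LPS}, the local motivic zeta function is $Z_\mot(T) = (\L-1)\sum_m [\cX_m]\L^{-nm}T^m$.

Let $\cH$ be the Grothendieck ring of rational mixed Hodge structures with an automorphism of finite order. We also write $\L$ for $[\Q(-1)] \in \cH$. Let $q$ be a variable, and set $\Lambda := q^2\L$.

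\begin{definition}
The \emph{local cohomological zeta function} of $f$ is
\[
Z_\coh(T) := \sum_{m \geq 1} \sum_j \, [H^j_c(\cX_m,\Q)]\, q^j \Lambda^{-nm} T^m .
\]
A finite set $\cP \subset \Q$ is a \emph{set of candidate poles} for $Z_\coh(T)$ if this series lies in
\[
\cH[q^{\pm 1}]\Big[T, \frac{1}{1-\Lambda^aT^b}\Big]_{(a,b) \in \Z \times \Z_{>0},\ a/b \in \cP}.
\]
\end{definition}

This series determines all Betti numbers and mixed Hodge numbers of the groups $H^j_c(\cX_m)$. At $q=-1$, it becomes the Hodge realization of $Z_\mot(T)$, up to the factor $\L-1$.

\begin{theorem}\label{t:main}
If $f$ is nondegenerate, then $Z_\coh(T)$ has a set of candidate poles $\cP$ such that $\exp(2\pi i\alpha)$ is a nearby eigenvalue of monodromy for all $\alpha \in \cP$.
\end{theorem}

The set $\cP$ is explicit, and we also bound the orders of the poles (Theorem~\ref{t:poles}). Theorem~\ref{t:main} is not a formal consequence of the motivic monodromy conjecture: Example~\ref{e:newpole} gives a pole of $Z_\coh(T)$ that is absent from a set of candidate poles for $Z_\mot(T)$.

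When $\Newt(f)$ is simplicial, $\cP$ is contained in the set of candidate poles constructed in \cite{LPS}. So their set controls the cohomology groups of the contact loci as well as their classes. For other polyhedra, the specialization $q=-1$ already goes beyond \cite{LPS}. Taking invariants, putting $T=\L^{-s}$, and expanding at $\L=1$ then gives the local topological zeta function \cite[\S2.3]{DL98}.

\begin{corollary}
If $f$ is nondegenerate and $\alpha$ is a pole of the Hodge realization of $Z_\mot(T)$ or of the local topological zeta function, then $\exp(2\pi i\alpha)$ is a nearby eigenvalue of monodromy.
\end{corollary}

Section~\ref{s:beyond} lists the related statements that we do not prove.

\subsection{Background and motivation}

Denef and Loeser showed that the Euler characteristic of $\cX_m$ is the Lefschetz number of the $m$th iterate of the monodromy \cite{DL02}. Budur, Fern\'andez de Bobadilla, L\^e, and Nguyen proposed that, for isolated singularities, this identity comes from an isomorphism between $H^*_c(\cX_m)$ and the Floer cohomology of that iterate \cite{BFLN}. Theorem~\ref{t:main} lifts the monodromy conjecture to the same groups.

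In concrete terms, for large $m$ in a fixed residue class modulo a suitable integer, the Poincar\'e polynomial of $H^*_c(\cX_m)$ has the form
\[
\sum_{\alpha \in \cP} c_\alpha(m)\, q^{2(n+\alpha)m}.
\]
Here each $c_\alpha$ is a polynomial whose coefficients are rational functions of a root of $q$. The theorem says that every growth rate $\alpha$ in this expansion is detected by monodromy.

\subsection{Prior results}

\subsubsection{Monodromy conjectures}
For nondegenerate polynomials in three variables, the topological conjecture is due to Lemahieu and Van Proeyen \cite{LV}, and the $p$-adic and naive motivic conjectures to Bories and Veys \cite{BV}; see also \cite{Quek}. Esterov, Lemahieu, and Takeuchi treated the topological conjecture in four variables \cite{ELT}; see \cite{LPS, Selyanin} for corrections. The work closest to ours is \cite{LPS}, which proves the motivic conjecture for nondegenerate $f$ when $\Newt(f)$ is simplicial or $n=3$. For arbitrary polynomials, there are recent results on poles of order at least $n-1$ \cite{Esterov26} and on the so-called remarkable poles \cite{BSZ}. A symplectic version of the conjecture for simple poles is formulated in \cite{Symp} and proved there for irreducible plane curves.

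\subsubsection{Cohomology of contact loci}
A spectral sequence converging to $H^*_c(\cX_m)$ was constructed from a log resolution in \cite{BFLN}. For nondegenerate $f$, L\^e and Nguyen obtained one by stratifying according to the orders of the coordinates \cite{LN}, and we start from the same idea. The groups have been computed for plane curves \cite{dBdL} and for semihomogeneous singularities \cite{dLH}. See \cite{Budur} for recent work on loop spaces and mirror symmetry.

\subsection{Methods and structure of the paper}

From now on, $f$ is nondegenerate.

\subsubsection{Key definitions}
For a face $F$ of $\Newt(f)$, let $C_F$ be the closed cone that it spans. The cones $C_F$, for facets $F$ that lie in no coordinate hyperplane, are the maximal cones of a fan $\Delta$ with support $\R^n_{\geq 0}$. Each ray of $\Delta$ has a \emph{generator}. This is either a vertex of $\Newt(f)$, or a coordinate vector $e_i$ whose axis misses $\Newt(f)$, in which case we call it \emph{unbounded}. Let $\psi$ be the function that is linear on each cone, equal to $1$ on vertices, and equal to $0$ on unbounded generators.

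In Section~\ref{ss:notation} we fix a simplicial refinement $\Delta'$ of $\Delta$ with the same rays. If $\Newt(f)$ is simplicial, then $\Delta'=\Delta$. The next definition adapts \cite[\S1.4]{LPS} to the cones of $\Delta'$.

\begin{definition}
A cone $C \in \Delta'$ \emph{contributes} $\alpha$ if $\1=(1,\ldots,1)$ is a linear combination $\sum_g \lambda_g g$ of its generators and $\alpha = -\sum_g \lambda_g\psi(g)$. For a vertex $a$ among the generators of such a cone, let
\[
B(a) := \{ i : a_i = 1, \text{ and } g_i = 0 \text{ for all generators } g \neq a \text{ of } C \}.
\]
We call $a$ an \emph{apex} if $B(a) \neq \emptyset$. The cone $C$ is $\UB$ if $|B(a)|=1$ for some $a$.
\end{definition}

Let $o(\alpha)$ be the maximum of
\[
n+1-\dim C - \#\{\text{apices of } C\}
\]
over the cones $C \in \Delta'$ that contribute $\alpha$ and are not $\UB$. If there are none, set $o(\alpha)=0$. Theorem~\ref{t:main}, with $\cP = \{-1\} \cup \{\alpha : o(\alpha)>0\}$, follows from the next two theorems.

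\begin{theorem}\label{t:eigen}
If $\alpha$ is contributed by a cone of $\Delta'$ that is not $\UB$, then $\exp(2\pi i\alpha)$ is a nearby eigenvalue of monodromy.
\end{theorem}

\begin{theorem}\label{t:poles}
There are finitely many pairs $(a_k,b_k) \in \Z\times\Z_{>0}$ such that $Z_\coh(T)\prod_k (1-\Lambda^{a_k}T^{b_k})$ is a polynomial in $T$, and such that each $\alpha \neq -1$ equals $a_k/b_k$ for at most $o(\alpha)$ indices $k$.
\end{theorem}

\subsubsection{Eigenvalues}
In \cite{LPS}, building on \cite{Stapledon}, eigenvalues are found at general points of coordinate subspaces by a nonnegative formula involving local $h$-polynomials. For arbitrary polyhedra those points do not suffice \cite{ELT}, and Esterov has developed a tropical approach to the others \cite{Esterov21}. In Section~\ref{s:eigen} we integrate the multiplicity of an eigenvalue over small slices transverse to the coordinate subspaces. With this change, the formula of \cite{LPS} holds for every Newton polyhedron, and their nonvanishing theorem for local $h$-polynomials gives Theorem~\ref{t:eigen}.

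\subsubsection{Poles}
In Section~\ref{s:module} we make the duals of the groups $H^j_c(\cX_m)$ into a graded module over a semigroup ring, which acts by morphisms of mixed Hodge structures. This module is computed by a variant of the complexes that Borisov and Mavlyutov introduced in toric mirror symmetry \cite{BM, Borisov}. In Section~\ref{s:poles} we show that a pole at $\alpha$ forces the support of the module to contain a nonzero fixed point of a certain one-parameter group. After a toric degeneration, the complex is locally a Koszul complex for the mirror potential. The $\UB$ condition says that this potential has no critical point on the corresponding torus orbit.

\subsection{Notation}\label{ss:notation}

Let $[n]=\{1,\ldots,n\}$. For $I \subset [n]$, let $\R^I$ and $\A^I$ be the coordinate subspaces, and let $\T^I$ be the dense torus of $\A^I$. For $u \in \R^n_{\geq 0}$, let $N(u)$ be the minimum of $u$ on $\Newt(f)$, and let $f_u$ be $f_G$ for the face $G$ where it is attained. Volumes are normalized so that a unimodular simplex has volume $1$.

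Regard $\R^n$ as the span of $e_1,\ldots,e_n$ inside $\R^{n+2}$, which has basis $e_0,\ldots,e_{n+1}$. For $a \in \R^n$, set $\hat a := e_0+a-e_{n+1}$. Let $\cC$ be the cone generated by $e_0,\ldots,e_{n+1}$ and by the vectors $\hat a$, for $a$ a vertex of $\Newt(f)$. Each of these \emph{generators} spans a ray of $\cC$. The dual cone is
\[
\cC^\vee = \{ p=(p_0,u,m) \in \R^{n+2}_{\geq 0} : p_0+N(u) \geq m \}.
\]
Let $S = \cC^\vee \cap \Z^{n+2}$, and let $S^+ \subset S$ be the ideal where $p_1,\ldots,p_{n+1}$ are all positive. Write $|p| = p_0+\cdots+p_n$.

Fix $w \in \Z^n_{>0}$ that is \emph{generic}: as a linear function, it does not vanish identically on any nonzero space of the form $\Span(G-G) \cap \R^I$, with $G$ a compact face. The normal fan of the polyhedron
\[
\Pi := \{ p \in \cC^\vee : p_i \geq w_i \text{ for } i \in [n], \ p_{n+1} \geq 1 \}
\]
subdivides $\cC$ and has the same rays. Let $\cT$ be a regular triangulation refining it, with no new rays. We need two properties of $\cT$.

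\begin{enumerate}
\item[(T1)] The generators of a cone of $\cT$, other than $e_1,\ldots,e_{n+1}$, all lie in $p^\perp$ for some $p \in S^+$.
\item[(T2)] $\cT$ induces a simplicial refinement $\Delta'$ of $\Delta$. On each cone of $\Delta$, it refines the following subdivision into \emph{cells}. Take a linear function $\phi$ with $\phi(a) \geq 0$ at the vertices and $\phi(e_i) \geq w_i$ at the unbounded generators of the cone. The generators at which equality holds span a cell.
\end{enumerate}

For (T1), take a multiple of a rational point of the corresponding face of $\Pi$. For (T2), consider the faces of $\cC$ that contain $e_0$ but not $e_{n+1}$. They are cut out by the covectors $(0,u,m)$ with $0<m\leq N(u)$. Each is a pyramid with apex $e_0$, and the projection to $\R^n$ maps its base isomorphically onto a cone of $\Delta$. Every cone of $\Delta$ arises in this way, and this defines $\Delta'$. The cells are the restriction of the normal fan of $\Pi$ to these bases.

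\section{Examples}

\subsection{A pole that the motivic zeta function does not have}

\begin{example}\label{e:newpole}
Let $f = x^3y^3z^5+x^5z^5+y^7z^7$, and call its exponents $a,b,c$, in this order. They are linearly independent, so $f$ is nondegenerate. They span a compact facet with normal $(6,4,1)$, which contributes $-11/35$ and has no apex. In the torus coordinates $X=xz$, $Y=yz$, $Z=1/z$, we have $f = X^3Y^3Z+X^5+Y^7$.

We compute the part of $Z_\coh(T)$ on which the automorphism has eigenvalues of order $35$. Stratify $\cX_m$ by the vector $u$ of orders of the coordinates. A stratum with $N(u)<m$ is an iterated affine bundle over $\{f_u=0\} \subset (\C^*)^3$, and the automorphism acts trivially on its cohomology. A stratum with $N(u)=m$ is the product of $\{f_u=1\}$ with an affine space. The orders of the eigenvalues there divide the lattice distance of the face from the origin, and $35$ divides this distance only for the faces containing both $b$ and $c$. So the relevant strata have
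\[
m=35k, \qquad u=(7k-j,\,5k-j,\,j), \qquad 1 \leq j \leq k.
\]
These vectors are pairwise incomparable, so the strata contribute as a direct sum.

Let $E \subset (\C^*)^2$ be the curve $X^5+Y^7=1$, and let $H \subset H^1_c(E)$ be the part with eigenvalues of order $35$, which has rank $24$. Up to a factor $\A^{3m-12k+j}$, the stratum is $E\times\C^*$ for $j<k$ and $(\C^*)^2 \smallsetminus E$ for $j=k$. Hence the coefficient of $[H]T^{35k}$ in $Z_\coh(T)$ is
\[
q(q+\Lambda)\sum_{j=1}^{k-1}\Lambda^{j-12k} + q^2\Lambda^{-11k}
= \frac{q\Lambda}{\Lambda-1}\Big( (1+q)\Lambda^{-11k} - (q+\Lambda)\Lambda^{-12k} \Big).
\]
Thus $-11/35$ lies in every set of candidate poles for $Z_\coh(T)$.

The factor $1+q$ reflects a cancellation in $Z_\mot(T)$ itself. By \cite[\S5.2]{LPS},
\[
Z_\mot(T) = \sum_{u \in \Z^3_{>0}} Y_{F(u)}(\L-1)^{3-\dim F(u)}\L^{-\<u,\1\>}T^{N(u)},
\]
where $F(u)$ is the face minimizing $u$ and the coefficients $Y_F$ have denominator $1-\L^{-1}T$. The covector $(1,1,-1)$ is $1$ on $a$ and $0$ on $b$ and $c$. So \cite[Lemma~5.2.2]{LPS} gives $Y_a=1$ and
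\[
Y_G+Y_{\operatorname{conv}(G,a)} = (\L-1)^{\dim G+1}/(1-\L^{-1}T)
\]
for each nonempty face $G$ of $[b,c]$. Write $u=(U-j,V-j,j)$. If $V<U<5V/3$, then the sum over $j$ telescopes to
\[
\frac{(\L-1)^3\L^{-U-1}T^{3U+2V+1}}{1-\L^{-1}T} - Y_G(\L-1)^{2-\dim G}\L^{1-U-V}T^{\min(5U,7V)},
\]
where $G$ is the face of $[b,c]$ minimizing $(U,V,0)$. If $U \leq V$ then $F(u)=b$, and if $U \geq 5V/3$ then $F(u)=c$. Summing over these three regions shows that
\[
\{-1,\,-1/5,\,-2/5,\,-5/21,\,-8/21,\,-12/35\}
\]
is a set of candidate poles for $Z_\mot(T)$. It does not contain $-11/35$.
\end{example}

\subsection{Orders of poles}

\begin{example}
The polynomial in \cite[Example~2.2.3]{LPS} has five variables, and the cones that contribute $-2$ are those containing $(1,1,0,0,0)$ and $(0,0,1,1,1)$. The usual bound for the order of this pole is the codimension of that edge, which is $4$. The edge has two apices, and every three-dimensional cone containing it has at least one, so $o(-2)=2$. The bound of Theorem~\ref{t:poles} is attained, because the topological zeta function computed there has a double pole at $-2$.
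\end{example}

\section{Nearby eigenvalues from transverse slices}\label{s:eigen}

In this section we prove Theorem~\ref{t:eigen}. The eigenvalue $1$ occurs on $H^0$ of the Milnor fiber, so we fix $\alpha \in \Q\smallsetminus\Z$. Let $\mult_\alpha(x)$ be the alternating sum of the multiplicities of $\exp(2\pi i\alpha)$ in the cohomology groups of the Milnor fiber at $x$. We set it to zero if $f(x) \neq 0$.

\subsection{Multiplicities near the origin}

For $J \subset [n]$, let $f_J$ be the restriction of $f$ to $\A^J$. A \emph{relevant facet} is a facet $F$ of some $\Newt(f_J)$, with $f_J \neq 0$, whose primitive inner normal $u \in \Z^J$ takes a positive value $N_F$ on $F$. The cones $C_F$ are exactly the cones of $\Delta$ that span a coordinate subspace and contain a vertex.

Let $Z=\{i \in J : u_i=0\}$, so that the unbounded generators of $C_F$ are the $e_i$ with $i \in Z$. Define a constructible function $\varphi_F$ on $\A^n$, vanishing outside $\T^Z$, by
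\[
\varphi_F(x) := \chi\big( \{ y \in \T^J : y_i=x_i \text{ for } i \in Z,\ f_F(y) \neq 0 \}/u(\C^*) \big).
\]
The following is the argument for Varchenko's formula \cite{Varchenko}, applied at points near the origin.

\begin{lemma}\label{l:acampo}
Near the origin, $\mult_\alpha = \sum_F \varphi_F$, where $F$ ranges over the relevant facets with $N_F\alpha \in \Z$.
\end{lemma}

\begin{proof}
The multiplicity is additive over the intersections of the Milnor fiber with the tori $\T^J$. Fix $J$ with $f_J \neq 0$, and let $\pi \colon X \to \A^J$ be given by a unimodular refinement of the normal fan of $\Newt(f_J)$. By nondegeneracy and properness, the toric boundary and the strict transform of $f_J=0$ form a normal crossing divisor over a neighborhood of the origin.

Apply A'Campo's formula \cite{ACampo}. Points on two or more components contribute nothing, and the strict transform contributes only to the eigenvalue $1$. What remains is the sum of $\chi\big((O_u \smallsetminus \{(f_J)_u=0\}) \cap \pi^{-1}(x)\big)$ over the rays $u$ along which $f_J$ has order $N>0$ with $N\alpha \in \Z$. Here $O_u$ is the orbit of the ray.

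If $u$ is normal to a facet $F$, this term is $\varphi_F(x)$. Otherwise $u$ lies in the relative interior of a normal cone $\sigma$ of dimension at least $2$. The torus with cocharacter space $\Span(\sigma)/\R u$ then acts freely on the set in question, so the term is zero.
\end{proof}

\subsection{Integrals over slices}

For $I \subset [n]$, define $\theta \colon \A^{[n]\smallsetminus I}\times\A^1 \to \A^n$ by $\theta(y,\eta)_i=\eta^{w_i}$ for $i \in I$ and $\theta(y,\eta)_j=\eta^{w_j}y_j$ for $j \notin I$. For a constructible function $\varphi$, set
\[
\<\varphi\>_I := \int_{\|y\| \leq \delta} \varphi(\theta(y,\eta))\, d\chi, \qquad 0<\eta\ll\delta\ll 1.
\]
This is linear in $\varphi$ and depends only on the germ of $\varphi$ at the origin.

For $C \in \Delta'$, let $\BBox_C$ be the set of lattice points $\sum_g c_g g$, where $g$ ranges over the generators of $C$ and $0 \leq c_g<1$. Let $\BBox^\circ_C$ be the subset where every $c_g$ is positive.

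\begin{proposition}\label{p:slice}
Let $F \subset \R^J$ be a relevant facet. Then
\[
\<\varphi_F\>_I = (-1)^{|J|-|I|-1}\sum_C |\BBox_C|/N_F,
\]
where $C$ ranges over the $|J|$-dimensional cones of $\Delta'$ in $C_F$ whose set of unbounded generators is $\{e_i : i \in I\}$.
\end{proposition}

\begin{proof}
Both sides vanish unless $I \subset Z$, so assume this, and let $k=|J|-|I|-1$. After division by a monomial, $f_F\circ\theta$ is a Laurent polynomial $g$ on the torus $\T' = (\T^{J\smallsetminus I}/u(\C^*))\times\C^*$. The left side is the Euler characteristic of the part of $\T'\smallsetminus\{g=0\}$ where the coordinates $y_j$, for $j \in Z\smallsetminus I$, lie in a small ball and $\eta$ has a fixed, much smaller value.

Let $\Omega$ be the cone of real cocharacters $(\xi,r)$ of $\T'$ with $r \geq 0$ and $\xi_j \geq 0$ for $j \in Z\smallsetminus I$. To a point in its interior, attach the linear function $\phi=w+\xi/r$ on $\R^J$. It is defined modulo $u$, and we normalize it to have minimum $0$ on $F$. Then $\phi(e_i)=w_i$ for $i \in I$, and $\phi(e_j)>w_j$ for $j \in Z\smallsetminus I$. In particular, the minimum is attained on a compact face $G$.

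The function $\phi$ is constant on $G$ and agrees with $w$ on $\R^I$. By genericity, $\Span(G-G)\cap\R^I=0$, so $G$ maps isomorphically onto its projection $\overline G \subset \R^{J\smallsetminus I}$. Thus the initial form of $g$ at $(\xi,r)$ is $f_G\circ\theta$, up to a monomial. Its zero locus is smooth, because $\T'$ surjects onto the torus with character lattice $\Span(G-G)\cap\Z^J$.

Choose a unimodular fan with support $\Omega$ on whose cones the support function of the Newton polytope of $g$ is linear. The associated toric variety is proper over $\A^{Z\smallsetminus I}\times\A^1$. Its fiber over the origin consists of the orbits whose cones meet the interior of $\Omega$. By the previous paragraph, the boundary and the closure of $\{g=0\}$ have normal crossings along this fiber. By A'Campo's formula for the function $\eta$, the left side is therefore
\[
\sum_{(\xi,r)} r\cdot\chi\big(O_{(\xi,r)}\smallsetminus\{f_G\circ\theta=0\}\big),
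\]
summed over the primitive ray generators in the interior of $\Omega$.

By Kouchnirenko's theorem \cite{Kouchnirenko}, each Euler characteristic here is $(-1)^k$ times the $k$-dimensional volume of the corresponding face of the Newton polytope of $g$. Forgetting the exponent of $\eta$ embeds the lattice $(\xi,r)^\perp$ in $u^\perp\cap\Z^{J\smallsetminus I}$ with index $r$. So the sum equals $(-1)^k\sum_G\Vol(\overline G)$, taken over the $k$-dimensional faces $G$ that arise in this way.

By (T2), the cones $C_G+\R^I_{\geq 0}$, for these $G$, are exactly the maximal cells of $C_F$ whose unbounded generators are indexed by $I$. Since $\Span(G)\cap\R^I=0$, the maximal cones of $\Delta'$ in such a cell are the cones $C_{G'}+\R^I_{\geq 0}$, where $G'$ ranges over the maximal simplices of a triangulation of $G$. The box of such a cone has $N_F\Vol(\overline{G'})$ elements. Summing over $G'$ finishes the proof.
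\end{proof}

\subsection{A nonnegative formula}

For $E \in \Delta'$, set $\ell(E) := \sum_C (-1)^{n-\dim C}$, summed over the cones $C \supset E$ of $\Delta'$ whose span is a coordinate subspace. This is the value at $1$ of the local $h$-polynomial of $\Delta'$ relative to $E$. That polynomial has nonnegative coefficients \cite[\S3.1]{LPS}, so $\ell(E) \geq 0$.

\begin{theorem}\label{t:formula}
Let $C_0=\R^{I_0}_{\geq 0}$ be a cone of $\Delta'$ all of whose generators are unbounded. Then
\[
\sum_{I \supset I_0}(-1)^{n-1-|I|}\<\mult_\alpha\>_I = \sum_E \ell(E+C_0)\cdot\#\{v \in \BBox^\circ_E : \psi(v)+\alpha \in \Z\},
\]
where $E$ ranges over the cones of $\Delta'$ with $E+C_0 \in \Delta'$.
\end{theorem}

\begin{proof}
Let $C$ be a maximal cone of $\Delta'$ in $C_F$, where $F \subset \R^J$ is a relevant facet. The set $\BBox_C$ represents the quotient of $\Z^J$ by the generators of $C$, and $\psi=u/N_F$ maps this group onto $\frac{1}{N_F}\Z/\Z$. Hence the number of $v \in \BBox_C$ with $\psi(v)+\alpha \in \Z$ is $|\BBox_C|/N_F$ if $N_F\alpha \in \Z$, and zero otherwise. It is also zero for a cone with no vertices.

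By Lemma~\ref{l:acampo} and Proposition~\ref{p:slice}, the left side is thus
\[
\sum_C (-1)^{n-\dim C}\,\#\{v \in \BBox_C : \psi(v)+\alpha \in \Z\},
\]
summed over the cones $C \supset C_0$ whose span is a coordinate subspace. Now write $\BBox_C$ as the disjoint union of the sets $\BBox^\circ_E$, for $E \subset C$, and exchange the sums.
\end{proof}

\subsection{Existence of eigenvalues}

Here we identify cones of $\Delta'$ with their sets of generators. The \emph{support} of a set of generators is the set of coordinates in which one of them is nonzero. We use the following result.

\begin{theorem}[{\cite[Theorem~4.1.3]{LPS}}]\label{t:LPS}
Let $E' \subset C$ be cones of $\Delta'$, where $C$ has support $[n]$. For $a \in C\smallsetminus E'$, let $V_a$ be the complement of the support of $C\smallsetminus\{a\}$, and let $\mathcal A$ be the set of such $a$ with $V_a \neq \emptyset$. Suppose that $C\smallsetminus E' = F_1\sqcup F_2\sqcup\mathcal A$, where $F_1\cup\mathcal A\cup E'$ has support $[n]$ and $F_2\cup E'$ has support $[n]\smallsetminus\bigcup_{a \in \mathcal A}V_a$. If no $V_a$ has exactly one element, then $\ell(E')>0$.
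\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:eigen}]
Let $C$ contribute $\alpha$ and not be $\UB$, and write $\1=\sum_g\lambda_g g$. Let $E$ be the face spanned by the generators with $\lambda_g \notin \Z$. Let $C_0$ be the face spanned by the unbounded generators, and let $E'=E+C_0$. The point $v=\sum_g(\lambda_g-\lfloor\lambda_g\rfloor)g$ lies in $\BBox^\circ_E$, and $\psi(v)+\alpha \in \Z$.

We check the hypotheses of Theorem~\ref{t:LPS}, following \cite[Lemma~3.3.4]{LPS}. Every $a \in C\smallsetminus E'$ is a vertex with $\lambda_a \in \Z$. If $i \in V_a$, then $\lambda_aa_i=1$, so $\lambda_a=a_i=1$. Thus $V_a=B(a)$, and no $V_a$ is a singleton.

Split the generators outside $E'\cup\mathcal A$ into $F_1$, where $\lambda_g>0$, and $F_2$, where $\lambda_g \leq 0$. All generators with $\lambda_g>0$ lie in $F_1\cup\mathcal A\cup E'$, so this set has support $[n]$. Suppose $i$ is outside the support of $F_2\cup E'$. In the sum $1=\sum_g\lambda_gg_i$, every term with $g_i \neq 0$ is then a positive integer. There is only one such term, so $i$ lies in some $V_a$. Conversely, each $V_a$ is disjoint from the support of $F_2\cup E'$.

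Hence $\ell(E')>0$, and the right side of Theorem~\ref{t:formula} is positive. So $\mult_\alpha$ does not vanish identically on any neighborhood of the origin.
\end{proof}

\section{A module structure on the cohomology of contact loci}\label{s:module}

\subsection{Overview}

Let $M^j_m := H^j_{\cX_m}(J_m,\Q)$ be cohomology with supports. It is dual to $H^{2nm-j}_c(\cX_m)(nm)$, so
\begin{equation}\label{e:dual}
Z_\coh(T) = \sum_{j,m}[(M^j_m)^\vee]\,q^{-j}T^m .
\end{equation}
Set $M := \bigoplus_{j,m}M^j_m\otimes\C$. Let $R := \C[S]$, with monomials $y^p$. We will make $M$ into an $R$-module.

Let $\cV$ be the set of $v \in \cC\cap(\Z^{n+1}\times\R)$ that are orthogonal to some $p \in S^+$. Let $\mathsf E$ be the exterior algebra over $\C$ on $\omega_0,\ldots,\omega_n$, with contractions $\iota_0,\ldots,\iota_n$. For $v \in \R^{n+2}$, put $\omega_v=\sum_{i=0}^n v_i\omega_i$. Define
\[
K := \bigoplus_{p \in S^+,\ v \in \cV,\ \<p,v\>=0} y^px^v\,\mathsf E .
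\]
With the convention that $y^px^v=0$ when $\<p,v\>>0$, this is an $R$-module.

Let $A \subset \cC$ consist of $e_0$ and the vectors $\hat a$, for all exponents $a$ of $f$. Let $c_{\hat a}$ be the coefficient of $x^a$ in $f$, and let $c_{e_0}=-1$. Define three $R$-linear operators on $K$ by
\[
d(y^px^v\omega) = y^px^v\,\omega_v\wedge\omega, \qquad
\mu = \sum_{b \in A}c_b\,x^b\,\omega_b\wedge, \qquad
\rho = \sum_{i=0}^n y^{e_i^*}\iota_i .
\]
They square to zero. They also anticommute, because $v_iy^{e_i^*}x^v=0$. We give $y^px^v\omega$ the bidegree $(j,m)=(\deg\omega+2|p|-2n,\ p_{n+1})$. Then $D := d+\mu+\rho$ is a differential of bidegree $(1,0)$.

\begin{theorem}\label{t:module}
There is a bigraded isomorphism $H(K,D)\cong M$. Under it, each $y^p \in R$ acts by morphisms of mixed Hodge structures
\[
M^j_m(-|p|) \longrightarrow M^{j+2|p|}_{m+p_{n+1}}
\]
that commute with the automorphisms of finite order.
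\end{theorem}

\subsection{Twisted de Rham cohomology}

Let $W$ be a regular function on a smooth variety $V$, and let $i \colon Z \to V$ be a locally closed subset. Write $H^j_Z(V,W)$ for algebraic de Rham cohomology with supports in $Z$, formed with the differential $d+dW\wedge$. It is the de Rham realization of an exponential mixed Hodge structure, obtained from the complex of mixed Hodge modules $(W|_Z)_*i^!\Q_V$ on $\A^1$. We use the following standard properties; see \cite[\S4]{KS} and \cite{FJ}.

\begin{enumerate}
\item[(E1)] Pullbacks, products with ordinary cohomology, Gysin isomorphisms, and the long exact sequences attached to closed subsets of $Z$ respect exponential mixed Hodge structures.
\item[(E2)] The group depends only on $W|_Z$. For two functions that agree on $Z$, the comparison map is multiplication by the exponential of their difference, which is a finite sum on local cohomology.
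\item[(E3)] If $W|_Z=0$, the group is the ordinary mixed Hodge structure $H^j_Z(V)$. Ordinary mixed Hodge structures form a full subcategory of the exponential ones.
\item[(E4)] The group is zero if $Z=Z'\times\A^r$ and $W$ is a nonconstant affine-linear function on every fiber $\A^r$.
\end{enumerate}

Fix $m \geq 1$. Let $V$ be the space of tuples $\gamma=(\gamma_0,\ldots,\gamma_n)$ of series $\gamma_i=\sum_k\gamma_{i,k}t^k$, truncated at large orders, with $\gamma_{i,0}=0$ for $i \geq 1$. We consider finitely many cohomological degrees at a time, and take the truncation orders large compared with these degrees and with $m$. The locus where some $\gamma_i$ is zero then has such large codimension that it does not affect these degrees, and we ignore it.

Write $[t^k]$ for the coefficient of $t^k$, and $\gamma^b=\prod_{i=0}^n\gamma_i^{b_i}$. Define
\[
W_m(\gamma) := [t^m]\Big(\gamma_0\cdot\big(f(\gamma_1,\ldots,\gamma_n)-t^m\big)\Big) = \sum_{b \in A}c_b\,[t^{-mb_{n+1}}]\gamma^b .
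\]
For $p=(p_0,u,m)$, let $V_p \subset V$ be the stratum where each $\gamma_i$ has order $p_i$. It has codimension $|p|-n$. It is the product of an affine space and a torus with coordinates $x_i=\gamma_{i,p_i}$.

Let $Z_m \subset V$ be the closed set where $\gamma^{\hat a}\equiv 0 \bmod t^m$ for all exponents $a$ of $f$. It contains $V_p$ exactly when $p \in S^+$. In that case $W_m$ restricts on $V_p$ to
\[
W_p := \sum_{b \in A\cap p^\perp}c_b\,x_0^{b_0}\cdots x_n^{b_n}.
\]

\begin{lemma}\label{l:reduce}
There are isomorphisms of exponential mixed Hodge structures $M^j_m\cong H^j_V(V,W_m)\cong H^j_{Z_m}(V,W_m)$.
\end{lemma}

\begin{proof}
The first is the usual comparison with Dwork cohomology \cite{DMSS}. The function $W_m$ is linear in $\gamma_0$, and it is identically zero in $\gamma_0$ exactly over $\cX_m$. Now apply (E1), (E3), and (E4).

For the second, suppose $k := m-p_0-N(u)>0$. On $V_p$, the function $W_m$ is affine-linear in the coordinates $\gamma_{i,p_i+k}$, with coefficients $\partial(x_0f_u)/\partial x_i$ for $0 \leq i \leq n$. By nondegeneracy, these have no common zero on the torus. By (E4), the strata outside $Z_m$ contribute nothing.
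\end{proof}

\subsection{Logarithmic forms on the strata}

Each $V_p$ is smooth and affine, so the local cohomology of $\mathcal O_V$ along $V_p$ is a single module $\mathcal L_p$, in degree $|p|-n$. To obtain it, invert all $\gamma_{i,k}$ with $k \leq p_i$, and then divide by the span of the monomials that have no pole in some $\gamma_{i,k}$ with $k<p_i$.

Filtering $Z_m$ by codimension shows that local cohomology along $Z_m$ is computed by the Cousin complex $\bigoplus_p\mathcal L_p$. The sum is over $p \in S^+$ with $p_{n+1}=m$. The differential is the signed sum of the natural maps $\mathcal L_p\to\mathcal L_{p+e_i^*}$, which take the polar part along $x_i=0$. The twisted de Rham complex of this Cousin complex computes $H^*_{Z_m}(V,W_m)$.

Let $\delta_p$ be the product of the forms $\dlog\gamma_{i,k}$ with $k<p_i$, viewed as a form with coefficients in $\mathcal L_p$. It has even total degree $2|p|-2n$. Let $K_m$ be the part of $K$ with $p_{n+1}=m$. Substituting $\dlog x_i$ for $\omega_i$, we map $K_m$ to the twisted de Rham complex by
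\begin{equation}\label{e:forms}
y^px^v\omega \longmapsto x_0^{v_0}\cdots x_n^{v_n}\,\omega\wedge\delta_p .
\end{equation}

\begin{proposition}\label{p:qis}
The map \eqref{e:forms} is a quasi-isomorphism.
\end{proposition}

\begin{proof}
For $k<p_i$, both $\gamma_{i,k}$ and $d\gamma_{i,k}$ kill $\delta_p$. So $dW_m\wedge\delta_p=dW_p\wedge\delta_p$, and the twisted de Rham differential corresponds to $d+\mu$. All $v_i$ are nonnegative. So the polar part of \eqref{e:forms} along $x_i=0$ vanishes if $v_i>0$, and equals $x^v\iota_i\omega\wedge\delta_{p+e_i^*}$ if $v_i=0$. Thus the Cousin differential corresponds to $\rho$, and \eqref{e:forms} is a map of complexes.

Filter both sides by $|p|$. These filtrations are finite in each degree, so it suffices to treat one stratum. Forgetting $v_{n+1}$ is injective on $p^\perp$. It identifies $\cV\cap p^\perp$ with the set $P_0$ of lattice points in the cone spanned by the exponents of $W_p$. By the Gysin isomorphism and homotopy invariance, we must show that
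\[
\C[P_0]\otimes\mathsf E \longrightarrow \C[\Z^{n+1}]\otimes\mathsf E
\]
is a quasi-isomorphism for $d+dW_p\wedge$.

The set $P_0$ is cut out by finitely many integral inequalities $\xi \geq 0$, and we impose them one at a time. At each step the quotient complex is spanned by terms $x^v\omega$ with $\xi(v)<0$. On it, the anticommutator of the differential with contraction by $\xi$ sends $x^v\omega$ to
\[
\Big(\xi(v)+\sum_{b \in A\cap p^\perp} c_b\,\xi(b)\,x^b\Big)x^v\omega .
\]
The first term is a nonzero scalar, and the second strictly increases $\xi(v)$. So this operator is invertible, and the quotient is acyclic.
\end{proof}

\subsection{Compatibility with Hodge structures}

\begin{proof}[Proof of Theorem~\ref{t:module}]
The isomorphism is given by Lemma~\ref{l:reduce} and Proposition~\ref{p:qis}. The substitution $t\mapsto e^{2\pi i/m}t$ preserves $W_m$. Since $\<p,v\>=0$, it multiplies the form \eqref{e:forms} by $\exp(-2\pi iv_{n+1})$. This scalar depends only on $v$, so the automorphisms commute with $R$.

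Fix $p' \in S$, and let $m'=p'_{n+1}$. We express multiplication by $y^{p'}$ through the operations in (E1). Let $\Phi$ be the automorphism of $V\times\C^*$ that multiplies $\gamma_{i,k}$ by $s^{mp'_i-m'k}$, where $s$ is the coordinate on $\C^*$. It preserves each stratum, and
\[
W_m\circ\Phi = \sum_{b \in A}c_b\,s^{m\<p',b\>}\,[t^{-mb_{n+1}}]\gamma^b .
\]
This function extends to $V\times\A^1$. Let $W'$ be its restriction to $s=0$. Multiplying by $\dlog s$, pulling back by $\Phi$, and taking the residue at $s=0$ gives a morphism
\begin{equation}\label{e:sp}
H^j_{Z_m}(V,W_m)\longrightarrow H^j_{Z_m}(V,W').
\end{equation}
Modulo $\dlog s$, the pullback by $\Phi$ multiplies the form \eqref{e:forms} by $s^{m\<p',v\>}$, and the exponent is a nonnegative integer. So on cocycles from $K_m$, the map \eqref{e:sp} keeps the terms with $\<p',v\>=0$ and discards the others.

Next, consider the closed embedding $(\gamma_i)\mapsto(t^{p'_i}\gamma_i)$ of $V$ into the space $V'$ whose truncation orders are larger by $p'_i$. It has codimension $|p'|$ and maps $Z_m$ into $Z_{m+m'}$. It pulls $W_{m+m'}$ back to
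\[
\sum_{b \in A}c_b\,[t^{-mb_{n+1}-\<p',b\>}]\gamma^b .
\]
On $Z_m$, the series $\gamma^b$ has order at least $-mb_{n+1}$, so this function agrees with $W'$ there. By (E1) and (E2), we obtain a morphism
\[
H^j_{Z_m}(V,W')(-|p'|)\longrightarrow H^{j+2|p'|}_{Z_{m+m'}}(V',W_{m+m'}).
\]
A function that vanishes on $Z_m$ kills every $\delta_p$, so this morphism just replaces $\delta_p$ by $\delta_{p+p'}$. Its composite with \eqref{e:sp} is multiplication by $y^{p'}$. By (E3) and Lemma~\ref{l:reduce}, the composite is a morphism of ordinary mixed Hodge structures.
\end{proof}

\section{Fake poles for the local cohomological zeta function}\label{s:poles}

For $\alpha \in \Q_{<0}$, let $\chi_\alpha=(1,\ldots,1,\alpha) \in \Q^{n+2}$. A positive multiple of it is a one-parameter subgroup of the torus of $\Spec R$. Its fixed locus $\Fix_\alpha$ is cut out by the monomials $y^p$ with $|p|+\alpha p_{n+1} \neq 0$. The coordinate ring of $\Fix_\alpha$ is positively graded by $m=p_{n+1}$. We will deduce Theorem~\ref{t:poles} from a bound on the dimension of $\Supp M\cap\Fix_\alpha$.

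\subsection{Finite generation}

Give $y^px^v\omega$ the auxiliary degree $h=2v_0-\deg\omega$. Every $b \in A$ has $b_0=1$. So each graded piece $K^h$ is a finitely generated $R$-module, and $K^h=0$ for $h<-n-1$. The operator $\mu+\rho$ raises $h$ by one, and $d$ lowers it by one.

\begin{lemma}\label{l:finite}
The $R$-modules $H(K,\mu+\rho)$ and $M$ are finitely generated, and $\Supp M\subset\Supp H(K,\mu+\rho)$. The monomials $y^{e_i^*}$, for $0 \leq i \leq n$, annihilate $M$.
\end{lemma}

\begin{proof}
Let $\vartheta_i=\sum_{b \in A}c_bb_ix^b$, for $0 \leq i \leq n$. These operators commute with $\mu+\rho$. Each $\vartheta_i$ is the anticommutator of $\mu+\rho$ with $\iota_i$, so it acts by zero on $H(K,\mu+\rho)$.

For $p \in S^+$, a nonzero $W_p$ is one of $-x_0$, $x_0f_G$, or $x_0(f_G-1)$, where $G$ is a compact face. None of these has a critical point on the torus. For the second this is nondegeneracy, and for the third it follows from Euler's identity for $f_G$. Every face of $\cC\cap p^\perp$ is again cut out by an element of $S^+$. So the $\vartheta_i$ have no common zero on $\Spec\C[\cV\cap p^\perp]$ other than the vertex, and this graded ring is finite over $\C[\vartheta]$.

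The span of the $x^v$, for $v \in \cV$, embeds in a finite product of such rings. Hence $K$ is finite over $R[\vartheta]$, and $H(K,\mu+\rho)$ is finite over $R$.

Let $M_{\leq k}\subset M$ be the submodule of classes represented by $D$-cocycles in $\bigoplus_{h \leq k}K^h$. The component of such a cocycle in $K^k$ is killed by $\mu+\rho$. If it equals $(\mu+\rho)\eta$ with $\eta \in K^{k-1}$, then subtracting $D\eta$ shows that the class lies in $M_{\leq k-1}$. So $M_{\leq k}/M_{\leq k-1}$ is a subquotient of $H^k(K,\mu+\rho)$. This gives the finiteness of $M$ and the inclusion of supports. Finally, $y^{e_i^*}$ is the anticommutator of $D$ with $\omega_i\wedge$.
\end{proof}

\begin{lemma}\label{l:constant}
Up to isomorphism, the bigraded $R$-module $M$ depends only on $\Newt(f)$.
\end{lemma}

\begin{proof}
Join two nondegenerate polynomials with the same Newton polyhedron by a line, with coordinate $z$. Let $B$ be the open subset of the line where the polynomial is nondegenerate and has this polyhedron. Form the complex $K\otimes\mathcal O(B)$, with coefficients $c_b(z)$. The proof of Lemma~\ref{l:finite} shows that its cohomology is finite over $R\otimes\mathcal O(B)$, hence finite over $\mathcal O(B)$ in each bidegree.

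The connection $\partial_z+\sum_b c_b'(z)x^b$ commutes with $D$ and with $R$. So each bigraded piece of the cohomology is a vector bundle with connection. In particular it is flat over $B$, and its fibers are the cohomology groups of the fibers of the complex. Parallel transport along a path in $B$ gives the required isomorphism.
\end{proof}

\subsection{A toric degeneration}

By Lemma~\ref{l:constant}, in studying $\Supp M$ we may assume that the exponents of $f$ are the vertices of $\Newt(f)$. We do so until the proof of Theorem~\ref{t:poles}. Then $A$ is the set of generators of $\cC$ other than $e_1,\ldots,e_{n+1}$.

Choose a convex piecewise linear function $\kappa$ on $\cC$ whose domains of linearity are the maximal cones of $\cT$. We may take $\kappa(e_0)=0$ and $\kappa(\cV)\subset\Z$. For $\epsilon \in \C$, define $\mu_\epsilon$ in the same way as $\mu$, using the rule
\[
x^b\cdot x^v=\epsilon^{\kappa(b)+\kappa(v)-\kappa(b+v)}\,x^{b+v}.
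\]
For $\epsilon \neq 0$, rescaling $x^v$ by $\epsilon^{\kappa(v)}$ identifies $\mu_\epsilon$ with the operator $\mu$ for the polynomial $f_\epsilon=\sum_a c_{\hat a}\epsilon^{\kappa(\hat a)}x^a$. For $\epsilon=0$, the product $x^b\cdot x^v$ vanishes unless $b$ and $v$ lie in a common cone of $\cT$.

Let $\pi\colon Y\to\Spec R$ be the proper toric morphism given by $\cT$. For $\tau \in \cT$, let $U_\tau\subset Y$ be the affine chart, with closed orbit $O_\tau$. Let $S^+_\tau$ be the set of lattice points of $\tau^\vee$ that are positive on those of $e_1,\ldots,e_{n+1}$ that lie in $\tau$. Define
\[
K(\tau) := \bigoplus_{p \in S^+_\tau,\ v \in \cV\cap\tau,\ \<p,v\>=0}y^px^v\,\mathsf E ,
\]
with differential $\mu_0+\rho$, where now $x^b=0$ for $b \notin \tau$. These glue to a complex $\mathcal K$ of coherent sheaves on $Y$, graded by $h$.

\begin{lemma}\label{l:sheaf}
The complex $(K,\mu_0+\rho)$ computes the hypercohomology of $\mathcal K$.
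\end{lemma}

\begin{proof}
The terms of $\mathcal K$ are direct sums of sheaves indexed by $v \in \cV$. Let $\sigma$ be the smallest cone of $\cT$ containing $v$. Choose a rational $\delta$ with $0<\delta w_i \leq 1$ for all $i$. The lattice points of $\delta\Pi$ are exactly $S^+$, and the support function of $\delta\Pi$ is linear on each cone of $\cT$ and zero on $\sigma$.

The face $\delta\Pi\cap\sigma^\perp$ therefore defines a nef $\Q$-divisor on the closure of $O_\sigma$, whose fan has convex support. The sheaf indexed by $v$ is the sheaf of sections of its round-down, tensored with $\mathsf E$. Its global sections are indexed by $S^+\cap v^\perp$. It has no higher cohomology, by Demazure vanishing for nef $\Q$-divisors \cite[\S9.3]{CLS}.
\end{proof}

The first step of the next proof is modeled on Borisov's comparison of his complex with the Jacobian ring \cite[\S3.2]{Borisov}.

\begin{lemma}\label{l:apex}
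Let $b \in A$ be a generator of $\tau \in \cT$, and let $i \in [n]$. Suppose that $b_i=1$ and that all other generators of $\tau$ have $i$th coordinate zero. Then the regular function $\sum_{j=0}^n b_j\,y^{e_j^*-e_i^*}$ on $U_\tau$ annihilates the cohomology of $K(\tau)$.
\end{lemma}

\begin{proof}
For $p \in S^+_\tau$, let $\tau_p\subset A$ be the set of generators of $\tau$ orthogonal to $p$. By (T1), the forms $\omega_g$, for $g \in \tau_p$, are linearly independent. Also by (T1), the exponents $v$ that occur with $y^p$ are exactly the sums $\beta+\sum_{g \in \tau_p}k_gg$. Here $k_g \in \Z_{\geq 0}$, and $\beta$ is a point of $\Z^{n+1}\times\R$ in the half-open parallelepiped spanned by $\tau_p$.

For fixed $p$ and $\beta$, the operator $\mu_0$ is the Koszul differential for the variables $x^g$, with $g \in \tau_p$. Its cohomology is represented by the elements $y^px^\beta\omega$ such that $\omega_g\wedge\omega=0$ for all $g \in \tau_p$. Let $K'$ be the span of all these elements.

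The set $\tau_{p+e_j^*}$ consists of the $g \in \tau_p$ with $g_j=0$, and $\iota_j$ anticommutes with $\omega_g\wedge$ for such $g$. So $\rho$ preserves $K'$. We may view $K(\tau)$ as a double complex with bidegree $(v_0,\,v_0-\deg\omega)$, and it has finitely many terms in each total degree. It follows that $(K',\rho)\to K(\tau)$ is a quasi-isomorphism.

The coefficient of $b$ in any $\beta$ is the integer $\beta_i$, so it is zero. Define
\[
H(y^px^\beta\omega) := y^{p-e_i^*}x^\beta\,\omega_b\wedge\omega .
\]
If $b \in \tau_p$, this is zero. Otherwise $p-e_i^* \in S^+_\tau$ and $\tau_p\subset\tau_{p-e_i^*}\subset\tau_p\cup\{b\}$. So $H$ maps $K'$ to itself. The anticommutator of $\iota_j$ with $\omega_b\wedge$ is $b_j$. Hence $\rho H+H\rho$ is multiplication by the stated function.
\end{proof}

\begin{proposition}\label{p:special}
If $\alpha \neq -1$, then $\dim\big(\Supp H^h(K,\mu_0+\rho)\cap\Fix_\alpha\big) \leq o(\alpha)$ for every $h$.
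\end{proposition}

\begin{proof}
Let $P$ be a point of this intersection other than the origin. By Lemma~\ref{l:sheaf}, the support of some cohomology sheaf of $\mathcal K$ meets $\pi^{-1}(P)$. The differential preserves the grading in which $y^px^v\omega$ has weight $\<p,\chi_\alpha\>+\deg\omega-v_0$, so this support is invariant under $\chi_\alpha$. The fiber $\pi^{-1}(P)$ is complete and invariant. Thus their intersection contains a fixed point. It lies in an orbit $O_\tau$ with $\chi_\alpha \in \Span(\tau)$.

Some monomial $y^p$ with $p_{n+1}>0$ is nonzero at $P$, so $e_{n+1} \notin \tau$. The covector $e_0^*+e_{n+1}^*$ vanishes on all generators of $\cC$ except $e_0$ and $e_{n+1}$. Its value on $\chi_\alpha$ is $1+\alpha \neq 0$, so $e_0 \in \tau$. Hence $\tau$ is the pyramid over a cone $C \in \Delta'$. The relation $\chi_\alpha \in \Span(\tau)$ says that $C$ contributes $\alpha$.

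For each apex $a$ of $C$, choose $i(a) \in B(a)$ and apply Lemma~\ref{l:apex} to $\hat a$. On $O_\tau$, the monomial $y^{e_j^*-e_{i(a)}^*}$ in that lemma survives exactly when $j \in B(a)$. So the cohomology sheaves of $\mathcal K$ meet $O_\tau$ only where
\[
\sum_{j \in B(a)}y^{e_j^*-e_{i(a)}^*}=0 \qquad\text{for all apices } a.
\]
If $C$ is $\UB$, one of these equations reads $1=0$, which is impossible. So $C$ is not $\UB$.

The sets $B(a)$ are disjoint, so the nontrivial characters in these equations are linearly independent. The equations therefore cut out a subset of $O_\tau$ whose codimension is the number of apices. Since $\dim O_\tau=n+1-\dim C$, this subset has dimension at most $o(\alpha)$. We have shown that $P$ lies in the image of one of these finitely many subsets.
\end{proof}

\begin{corollary}\label{c:support}
If $\alpha \neq -1$, then $\dim(\Supp M\cap\Fix_\alpha) \leq o(\alpha)$.
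\end{corollary}

\begin{proof}
Treat $\epsilon$ as a variable, and let $Q^h$ be the $h$th cohomology of $(K[\epsilon],\mu_\epsilon+\rho)$. It is a finitely generated $R[\epsilon]$-module, graded by $m$. For $c \in \C$, there is an exact sequence
\[
0\to Q^h/(\epsilon-c)Q^h\to H^h(K,\mu_c+\rho)\to\ker(\epsilon-c\colon Q^{h+1}\to Q^{h+1})\to 0 .
\]
The set $\Supp Q^h\cap(\Fix_\alpha\times\A^1)$ is a closed family of cones over $\A^1$, so its fiber dimension is upper semicontinuous. By Proposition~\ref{p:special} and the sequence for $c=0$, the fiber over $0$ has dimension at most $o(\alpha)$. Hence, for $c$ outside a countable set, the same bound holds over $c$ for all $h$.

Choose such a $c \neq 0$ for which $f_c$ is nondegenerate. This excludes only finitely many more values, because $f_1=f$. The exact sequence and Lemma~\ref{l:finite} give the claim for $f_c$, and Lemma~\ref{l:constant} transfers it to every nondegenerate polynomial with the same Newton polyhedron.
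\end{proof}

\subsection{From supports to poles}

\begin{proof}[Proof of Theorem~\ref{t:poles}]
Say that $r \in \Q[S]$ has \emph{type} $(a,b)$ if all of its monomials $y^p$ have $|p|=-a$ and $p_{n+1}=b>0$. We call $a/b$ its \emph{slope}.

Suppose that $r_1,\ldots,r_l$ have types $(a_k,b_k)$ and have no common zero on $\Supp M$ other than the origin. By Theorem~\ref{t:module}, their Koszul complex on $M$, with the appropriate Tate twists, is a complex of mixed Hodge structures with automorphism. By Lemma~\ref{l:finite}, its homology is finite-dimensional. Taking the alternating sum over the Koszul degree and using \eqref{e:dual}, we find that
\begin{equation}\label{e:denominator}
Z_\coh(T)\prod_k(1-\Lambda^{a_k}T^{b_k})\quad\text{is a polynomial in } T.
\end{equation}

Choose a finite set of monomial generators of $R$. Those with $p_{n+1}=0$ annihilate $M$. So \eqref{e:denominator} holds for the list of the remaining ones, and this gives a first denominator.

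Let $\alpha \neq -1$ be a slope in this list. On $\Supp M$, the generators of the other slopes cut out a subset of $\Fix_\alpha$. By Corollary~\ref{c:support} and graded Noether normalization, at most $o(\alpha)$ further elements of slope $\alpha$ cut this subset down to the origin. They can be chosen with rational coefficients. So \eqref{e:denominator} holds for a denominator whose factors of slope $\alpha$ form a product $D_\alpha$ of at most $o(\alpha)$ terms. Let $D_{-1}$ be the product of the factors of slope $-1$ in the first denominator.

The group $\cH$ is free on the simple objects, so $\cH[q^{\pm1}]$ is a free module over $\Z[\Lambda^{\pm1}]$. In a basis of this module, $Z_\coh(T)$ has finitely many nonzero coordinates. Each lies in the fraction field of the unique factorization domain $\Z[\Lambda^{\pm1},T]$, where factors $1-\Lambda^aT^b$ of different slopes are coprime. The reduced denominator of each coordinate divides all of the denominators constructed above, so it divides $\prod_\alpha D_\alpha$. This product has the required properties.
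\end{proof}

\section{Beyond the nondegenerate case}\label{s:beyond}

The natural general statement is Theorem~\ref{t:main} for an arbitrary polynomial $f$. It would imply the local topological monodromy conjecture in full, and we do not prove it. Both halves of our argument use nondegeneracy. In Section~\ref{s:eigen} it makes the slice integrals combinatorial, and in Lemma~\ref{l:reduce} it concentrates the cohomology on the arrangement of coordinate subspaces $Z_m$.

For nondegenerate $f$, three further statements lie outside the results above. First, our method works with cohomology, so it does not lift the conclusion for nonsimplicial polyhedra to the Grothendieck ring of varieties. Second, we obtain eigenvalues of monodromy, and make no claim about roots of the Bernstein--Sato polynomial. Third, we do not know whether every $\alpha \neq -1$ with $o(\alpha)>0$ is a pole of $Z_\coh(T)$. Example~\ref{e:newpole} shows that the corresponding statement for $Z_\mot(T)$ is false.

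\end{document}
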